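\documentclass[10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\def\IQ{\mathbb Q}
\def\IZ{\mathbb Z}
\def\IC{\mathbb C}
\def\Oo{\mathcal O}
\def\Ll{\mathcal L}
\def\Zz{\mathcal Z}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\fP{\mathfrak P}
\def\one{\mathbf 1}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{Nm}

\title{Power integral bases of abelian number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 11R04, 11R20; Secondary 11D61, 11J87}

\keywords{Monogenic fields, Hasse's problem, minimal index, abelian number fields, Laurent's Theorem}

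\begin{document}

\begin{abstract}
We prove that for each $d\geq 1728$ only finitely many cyclic number fields of degree $d$ have a power integral basis.
The same holds for all abelian fields of degree $d$, unless $d$ belongs to an explicit set with $O(\sqrt{x}\log x)$ elements up to $x$.
Gras had obtained this finiteness in the 1980s for degrees coprime to $6$.
We also settle every degree $d>2$ that is divisible by neither $3$ nor $4$.
In all these cases the minimal index tends to infinity with the discriminant.
\end{abstract}

\maketitle

\section{Introduction}
This article is concerned with the finiteness aspect of Hasse's problem on power integral bases.
We settle it for cyclic fields of every sufficiently large degree, and for abelian fields of almost every degree.

Let $K$ be a number field with ring of integers $\Oo_K$. By an \emph{integral generator} of $K$ we mean an element $\theta\in\Oo_K$ with $K=\IQ(\theta)$. Its index is
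\begin{equation*}
I(\theta)=[\Oo_K:\IZ[\theta]],
\end{equation*}
and the \emph{minimal index} of $K$ is
\begin{equation*}
\ind(K)=\min\{I(\theta)\,;\ \theta \text{ is an integral generator of } K\}.
\end{equation*}
The field $K$ has a power integral basis, or is \emph{monogenic}, if $\ind(K)=1$.
Hasse asked for a description of the monogenic fields. This is Problem 6 in Narkiewicz's list \cite{Narkiewicz}, and we refer to \cite{EvertseGyory, Gaal, Nakahara} for its history.

Among the abelian fields, the cyclotomic fields and their maximal real subfields are monogenic, but these provide only finitely many examples in each degree.
In small degree there are infinite families. One can take all quadratic fields, or Shanks's cyclic cubic fields \cite{Shanks} defined by $X^3-tX^2-(t+3)X-1$ with $t^2+3t+9$ squarefree. For cyclic quartic families see \cite{MNSU}.
This leads to the following question.

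\begin{question}\label{quest}
Let $d$ be a sufficiently large integer. Are there only finitely many monogenic cyclic fields of degree $d$? Does the same hold for abelian fields?
\end{question}

M.-N. Gras \cite{GrasPrime} proved that a monogenic cyclic field of prime degree $d\geq 5$ is the maximal real subfield of a cyclotomic field.
She also showed \cite{GrasBesancon, GrasParis} that there are only finitely many monogenic abelian fields of degree $d$ whenever $d$ is coprime to $6$.
Her method was carried over to other settings by Cougnard \cite{Cougnard} and by G. Gras \cite{GGras}.
It rests on a congruence that bounds a ramified prime in terms of $d$, provided its ramification index is not $2$, $3$, $4$ or $6$.
These four indices are genuine exceptions to the congruence. If $d$ is even or divisible by $3$, it therefore puts no bound on the conductor.

For such degrees there are many results on particular families; recent examples are \cite{KNSU} on composites of cyclotomic and quadratic fields, and \cite{Koenig} on cyclic sextic fields.
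The general finiteness theorems on discriminant equations, which go back to Birch and Merriman and to Gy\H{o}ry (see \cite{EvertseGyory}), do not apply to Question \ref{quest}, since they require a fixed field or a fixed discriminant.

For a finite abelian group $G$ we write
\begin{equation*}
G[12]=\{g\in G\,;\ g^{12}=1\}.
\end{equation*}
Our main result is the following.

\begin{theorem}\label{Thm:1}
Let $G$ be a finite abelian group with
\begin{equation}\label{hyp}
|G|\geq 12\,|G[12]|^2,
\end{equation}
and let $N\geq 1$. Then there are only finitely many abelian number fields $K$ with $\Gal(K/\IQ)\cong G$ and $\ind(K)\leq N$.
\end{theorem}

If $G$ is generated by $r$ elements then $|G[12]|\leq 12^r$, so that (\ref{hyp}) holds as soon as $|G|\geq 12^{2r+1}$.
Moreover, $|G[12]|$ never exceeds the largest divisor of $|G|$ of the form $2^a3^b$. Hence we get the following corollary.

\begin{corollary}\label{Cor}
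Let $N\geq 1$.\\
(1) For each $d\geq 1728$ there are only finitely many cyclic fields $K$ of degree $d$ with $\ind(K)\leq N$.\\
(2) Let $d=2^a3^bd'$ with $d'$ coprime to $6$ and $d'\geq 12\cdot 2^a3^b$. Then there are only finitely many abelian fields $K$ of degree $d$ with $\ind(K)\leq N$.
\end{corollary}

Part (1) answers Question \ref{quest} for cyclic fields. Part (2) answers it for abelian fields in all but $O(\sqrt{x}\log x)$ of the degrees $d\leq x$.\footnote{For a given $u=2^a3^b$ at most $\min\{12u,x/u\}$ degrees $d\leq x$ are missed. For fixed $b$ the sum of these numbers over $a$ is $O(\sqrt x)$, and there are $O(\log x)$ values of $b$.}
For comparison, the degrees coprime to $6$ have density $1/3$.

Let us outline the proof. Put $H=G[12]$. Gras's congruence shows that the fixed field $F$ of $H$ belongs to a finite set, so we may regard $F$ as given.
If $\theta$ has bounded index, and $a,b\in G$ lie in different cosets of $H$, then $a\theta-b\theta$ is an $S$-unit for a fixed set of primes $S$.
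These $S$-units lie in a varying field, but their norms to $F$ lie in a fixed finitely generated group, to which Laurent's Theorem applies.

The main difficulty is to recover information on the differences from their norms.
We show that the cross ratios of the conjugates of $\theta$ take only finitely many values (Proposition \ref{Prop:cross}).
If they did not, they would vary along an algebraic curve, and we would obtain a contradiction from the product formula on this curve and an inequality for sums of ultrametrics (Lemma \ref{lem:ultra}).
Finally, each prime outside $S$ that ramifies in $K$ divides one of the cross ratios, and so the discriminant is bounded.
Only the first step requires $G$ to be abelian. The remaining steps give a finiteness result for arbitrary Galois fields with a large fixed normal subfield (Proposition \ref{Prop:Galois}).

Lemma \ref{lem:ultra} is modelled on classical bounds from design theory, namely Deza's bound for equidistant codes \cite{Deza} and Jungnickel's bound for difference matrices \cite{Jungnickel}.
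A bound of similar quadratic shape for a different problem, also obtained by summing over places, appears in \cite{DotProducts}.

Laurent's Theorem is ineffective, and so we get no explicit bound for the discriminants of the fields in Theorem \ref{Thm:1}.
We also stress that the abelian part of Question \ref{quest} is not settled for every large $d$.
An example at the end of the proof of Lemma \ref{lem:ultra} shows that the lemma cannot give a smaller exponent than $2$ in (\ref{hyp}).

When $|G[12]|=2$ a direct argument covers the small degrees as well. This gives a complete answer in the first class of even degrees, which includes all $d=2p$ with a prime $p\geq 5$.

\begin{theorem}\label{Thm:2}
Let $d>2$ be divisible by neither $3$ nor $4$, and let $N\geq 1$. Then there are only finitely many abelian number fields $K$ of degree $d$ with $\ind(K)\leq N$.
\end{theorem}

\section{Configurations whose differences have restricted norms}\label{sec:conf}
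Throughout this section $H$ is a group of order $m$ that acts freely on a finite set $X$ with $k$ orbits, and we assume that
\begin{equation}\label{k12m}
k\geq 12m.
\end{equation}
We put $n=|X|=km$, and we write $a\sim b$ if $a$ and $b$ lie in the same orbit. Sums over pairs are always sums over ordered pairs.

Let $\rho$ be a real-valued symmetric function on the pairs of distinct elements of $X$. We call $\rho$ \emph{ultrametric} if
\begin{equation*}
\rho(a,c)\geq\min\{\rho(a,b),\rho(b,c)\}
\end{equation*}
for all distinct $a,b,c$. We call $\rho$ \emph{split} if $\rho(a,b)=f(a)+f(b)$ for some real function $f$ on $X$. We also set
\begin{equation*}
E(\rho)=\sum_{a\sim b,\ a\neq b}\rho(a,b).
\end{equation*}
A family of sets is \emph{laminar} if any two of its members are nested or disjoint. We write $\one_A$ for the indicator function of $A$.
The first lemma is the familiar description of an ultrametric by a tree, with the root moved to a centroid.

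\begin{lemma}\label{lem:tree}
Let $\rho$ be ultrametric. Then there are a real function $f$ on $X$, a (possibly empty) laminar family $\Ll$ of sets $A\subset X$ with $2\leq |A|\leq n/2$, and weights $\ell_A>0$, such that for all $a\neq b$
\begin{equation*}
\rho(a,b)=f(a)+f(b)+\sum_{A\in\Ll}\ell_A\one_A(a)\one_A(b).
\end{equation*}
\end{lemma}
\begin{proof}
Let $r_0<\dots<r_s$ be the values of $\rho$. For $1\leq j\leq s$ the condition ``$a=b$ or $\rho(a,b)\geq r_j$'' defines an equivalence relation. Let $\mathcal P_j$ be the set of its classes. For $a\neq b$ we have
\begin{equation*}
\rho(a,b)=r_0+\sum_{j=1}^s(r_j-r_{j-1})\sum_{A\in\mathcal P_j}\one_A(a)\one_A(b),
\end{equation*}
and the union of the $\mathcal P_j$ is laminar. Call a class large if it has more than $n/2$ elements. We replace each large class $A$ by its complement $A^c$, using
\begin{equation*}
\one_A(a)\one_A(b)=\one_{A^c}(a)\one_{A^c}(b)+\left(\tfrac12-\one_{A^c}(a)\right)+\left(\tfrac12-\one_{A^c}(b)\right).
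\end{equation*}
Any two large classes meet, so they are nested, and so are their complements. A class that is not large lies either in $A$ or in $A^c$. Hence the new family is again laminar.
It remains to add up the weights of repeated sets, and to discard the sets with fewer than two elements, which contribute nothing for $a\neq b$.
\end{proof}

\begin{lemma}\label{lem:ultra}
Let $\rho$ and $\rho'$ be ultrametric, and suppose that
\begin{equation}\label{balance}
\sum_{h\in H}\left(\rho(ha,hb)+\rho'(ha,hb)\right)=0\qquad\text{whenever } a\not\sim b.
\end{equation}
Then $E(\rho)+E(\rho')\geq 0$. If equality holds then $\rho$ and $\rho'$ are both split.
\end{lemma}
\begin{proof}
Put $E=E(\rho)+E(\rho')$, and suppose that $E\leq 0$. We have to show that $E=0$ and that $\rho$ and $\rho'$ are split.

Apply Lemma \ref{lem:tree} to $\rho$ and $\rho'$, and let $f$ and $f'$ be the resulting functions. Translating the two weighted families by the elements of $H$ gives $2m$ weighted laminar families $\Ll_1,\ldots,\Ll_{2m}$. For all $a,b\in X$, including $a=b$, we set
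\begin{equation*}
B_i(a,b)=\sum_{A\in\Ll_i}\ell_{i,A}\one_A(a)\one_A(b)\geq 0,\qquad B(a,b)=\sum_{i=1}^{2m}B_i(a,b),
\end{equation*}
where $\ell_{i,A}$ is the weight of $A$ in $\Ll_i$. The numbers $u_a=-\sum_{h\in H}(f(ha)+f'(ha))$ depend only on the orbit of $a$, and for $a\neq b$ we have
\begin{equation*}
B(a,b)=u_a+u_b+\sum_{h\in H}\left(\rho(ha,hb)+\rho'(ha,hb)\right).
\end{equation*}
In particular, (\ref{balance}) gives
\begin{equation}\label{Bcross}
B(a,b)=u_a+u_b\qquad (a\not\sim b).
\end{equation}
Let $U=\sum_a u_a$. We split the sum of all entries of $B$ into the three non-negative parts
\begin{align}
D&=\sum_aB(a,a),\nonumber\\
W&=\sum_{a\sim b,\ a\neq b}B(a,b)=2(m-1)U+mE\leq 2(m-1)U,\label{W}\\
C&=\sum_{a\not\sim b}B(a,b)=2m(k-1)U.\label{C}
\end{align}
By (\ref{C}) we have $U\geq 0$. If $U=0$ then $C=W=E=0$. Since every member of $\Ll_i$ has at least two elements, all families $\Ll_i$ are then empty, and so $\rho$ and $\rho'$ are split. We assume from now on that $U>0$, and derive a contradiction.

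First we control the negative values of $u_a$. Let $\nu=\max\{0,-\min_au_a\}$. If $\nu>0$ then $u_a=-\nu$ on one orbit, and by (\ref{Bcross}) we have $u_a\geq\nu$ on all other orbits. Writing $u_a^+=\max\{u_a,0\}$ and using (\ref{k12m}), we get in any case
\begin{equation}\label{nu}
\sum_au_a^+=U+m\nu\qquad\text{and}\qquad U\geq (k-2)m\nu\geq 10m^2\nu.
\end{equation}

Next we bound $D$. Fix $i$. As $\Ll_i$ is laminar, we can list the elements of $X$ as $a_1,\ldots,a_n$ in such a way that each $A\in\Ll_i$ consists of consecutive elements. Since $|A|\geq 2$, we have
\begin{equation*}
\sum_aB_i(a,a)=\sum_{A\in\Ll_i}\ell_{i,A}|A|\leq 2\sum_{A\in\Ll_i}\ell_{i,A}(|A|-1)=2\sum_{j=1}^{n-1}B_i(a_j,a_{j+1}).
\end{equation*}
If $a_j\not\sim a_{j+1}$ then $B_i(a_j,a_{j+1})\leq u_{a_j}^++u_{a_{j+1}}^+$ by (\ref{Bcross}). Hence
\begin{equation*}
\sum_aB_i(a,a)\leq 4(U+m\nu)+\sum_{a\sim b,\ a\neq b}B_i(a,b).
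\end{equation*}
Summing over $i$, and using (\ref{W}) and (\ref{nu}), we find
\begin{equation}\label{D}
D\leq 8mU+8m^2\nu+W\leq (10m-1)U.
\end{equation}

Now we bound the sum of all entries of $B_i$. The maximal members of $\Ll_i$, together with the singletons not covered by them, partition $X$ into parts of size at most $n/2$.
As long as there are four or more parts, we can merge the two smallest ones without violating this bound. We end up with at most three parts, and their sizes satisfy the triangle inequalities.
Hence there are complex numbers $\xi_a$ of modulus $1$ with $\sum_a\xi_a=0$ such that $\xi_a$ is constant on each member of $\Ll_i$. It follows that
\begin{align*}
\sum_{a,b}B_i(a,b)=\sum_{A\in\Ll_i}\ell_{i,A}\Big|\sum_{a\in A}\xi_a\Big|^2
&\leq\sum_{j=1}^{2m}\sum_{A\in\Ll_j}\ell_{j,A}\Big|\sum_{a\in A}\xi_a\Big|^2\\
&=\sum_{a,b}B(a,b)\xi_a\overline{\xi_b}.
\end{align*}
In the last sum the pairs with $a\sim b$ contribute at most $D+W$. The sum of $(u_a+u_b)\xi_a\overline{\xi_b}$ over all pairs vanishes. So, by (\ref{Bcross}), the pairs with $a\not\sim b$ contribute
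\begin{equation*}
-\sum_{a\sim b}(u_a+u_b)\xi_a\overline{\xi_b}=-2\sum_{O}u_O\Big|\sum_{a\in O}\xi_a\Big|^2\leq 2m^2\nu,
\end{equation*}
where $O$ runs over the orbits and $u_O$ is the value of $u_a$ on $O$. Together with (\ref{W}), (\ref{nu}) and (\ref{D}) this yields
\begin{equation*}
\sum_{a,b}B_i(a,b)\leq D+W+2m^2\nu\leq (12m-2)U.
\end{equation*}
Finally, we sum over $i$ and compare with (\ref{C}). This gives $2m(k-1)U\leq 2m(12m-2)U$, and thus $k\leq 12m-1$, contradicting (\ref{k12m}).
\end{proof}

Up to the constant, the assumption (\ref{k12m}) is needed in Lemma \ref{lem:ultra}. To see this let $m$ be an odd prime, and let $H=\mathbb F_m$ act on $X=\mathbb F_m^*\times\mathbb F_m$ by translation of the second coordinate, so that $k=m-1$.
Let $\rho((x,y),(x',y'))$ be $m-1$ if $y/x=y'/x'$, and $-1$ otherwise, and let $\rho'=0$. Then (\ref{balance}) holds, but $E(\rho)<0$.

We will use the Mordell--Lang conjecture for tori, proved by Laurent, in the following form.

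\begin{theorem}[Laurent \cite{Laurent}]\label{Thm:Laurent}
Let $\Gamma$ be a finitely generated subgroup of $\IC^*$, and let $T$ be an irreducible closed subvariety of $(\IC^*)^q$. If $T\cap\Gamma^q$ is Zariski dense in $T$ then $T$ is a translate of a subtorus.
\end{theorem}

Let $Y\subset\IC^X$ be the Zariski open set of points $z=(z_a)_{a\in X}$ with pairwise distinct coordinates. For $a\not\sim b$ we put
\begin{equation*}
P_{ab}(z)=\prod_{h\in H}(z_{ha}-z_{hb}).
\end{equation*}
By a \emph{cross ratio} we mean a function on $Y$ of the form
\begin{equation*}
\lambda(z)=\frac{(z_{a_1}-z_{a_2})(z_{a_3}-z_{a_4})}{(z_{a_1}-z_{a_3})(z_{a_2}-z_{a_4})}
\end{equation*}
with distinct $a_1,\ldots,a_4\in X$. These four elements need not lie in distinct orbits.

\begin{proposition}\label{Prop:cross}
Let $\Gamma$ be a finitely generated subgroup of $\IC^*$, and let $\Zz$ be the set of all $z\in Y$ such that $P_{ab}(z)\in\Gamma$ whenever $a\not\sim b$. Then each cross ratio takes only finitely many values on $\Zz$.
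\end{proposition}
\begin{proof}
Let $Z$ be one of the finitely many irreducible components of the Zariski closure of $\Zz$ in $Y$. It suffices to show that each cross ratio $\lambda$ is constant on $Z$. Suppose it is not.

The $P_{ab}$ are the coordinates of a morphism from $Z$ to a torus $(\IC^*)^q$. Let $T$ be the closure of its image. As $\Zz\cap Z$ is dense in $Z$, Theorem \ref{Thm:Laurent} shows that $T$ is a translate of a subtorus, say of dimension $r\geq 0$.
Hence the function field $L=\IC(Z)$ contains algebraically independent elements $t_1,\ldots,t_r$ such that each $P_{ab}$ is a constant times a Laurent monomial in $t_1,\ldots,t_r$.

Extend these elements to a transcendence basis $t_1,\ldots,t_s$ of $L/\IC$. Since $\lambda$ is transcendental over $\IC$, the exchange property provides an index $j$ such that $\lambda$ is transcendental over $L_0=\IC(t_i\,;\ i\neq j)$. Put $t=t_j$. Then $L$ is a function field in one variable over $L_0$, and
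\begin{equation}\label{monomial}
P_{ab}=c_{ab}t^{e_{ab}}\qquad\text{with } c_{ab}\in L_0^* \text{ and } e_{ab}\in\IZ.
\end{equation}

For each place $w$ of $L/L_0$ let $v_w=\deg(w)\ord_w$, so that $\sum_wv_w(\alpha)=0$ for all $\alpha\in L^*$. We regard the coordinates $z_a$ as pairwise distinct elements of $L$, and we set
\begin{equation*}
\rho_w(a,b)=v_w(z_a-z_b).
\end{equation*}
Each $\rho_w$ is ultrametric, all but finitely many of them vanish, and
\begin{equation}\label{product}
\sum_wE(\rho_w)=0.
\end{equation}
Moreover, (\ref{monomial}) gives $\sum_{h\in H}\rho_w(ha,hb)=e_{ab}v_w(t)$ for $a\not\sim b$.

If $v_w(t)=0$ then Lemma \ref{lem:ultra} applies to $\rho=\rho_w$ and $\rho'=0$, and we get
\begin{equation}\label{ineq1}
E(\rho_w)\geq 0.
\end{equation}
If $w$ is a zero and $w'$ is a pole of $t$ then the lemma applies to $\rho=|v_{w'}(t)|\rho_w$ and $\rho'=v_w(t)\rho_{w'}$, and we get
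\begin{equation}\label{ineq2}
|v_{w'}(t)|E(\rho_w)+v_w(t)E(\rho_{w'})\geq 0.
\end{equation}
The zero divisor and the pole divisor of $t$ have the same degree $\kappa>0$. Hence the sum of the left-hand sides of (\ref{ineq2}) over all such pairs $(w,w')$ equals $\kappa\sum_{v_w(t)\neq 0}E(\rho_w)$.
In view of (\ref{product}), equality must hold in every instance of (\ref{ineq1}) and (\ref{ineq2}).

By Lemma \ref{lem:ultra} every $\rho_w$ is split, and therefore $v_w(\lambda)=0$ for all $w$. Thus $\lambda$ is algebraic over $L_0$, which is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{Thm:1}}\label{sec:proof1}
We regard all number fields as subfields of $\IC$. For a finite set $S$ of rational primes, an $S$-unit is a non-zero algebraic number that is a unit at all primes not lying above $S$.
We will use Hermite's Theorem that only finitely many fields of given degree are unramified outside $S$.

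Let $K$ be a Galois extension of $\IQ$ with group $G$, and let $\theta$ be an integral generator of $K$. For $1\neq g\in G$ we put
\begin{equation*}
\delta_g=g\theta-\theta\neq 0,
\end{equation*}
and we write $\fa_g$ for the ideal of $\Oo_K$ generated by all $g\alpha-\alpha$ with $\alpha\in\Oo_K$.
This ideal depends only on the subgroup generated by $g$, and $h(\fa_g)=\fa_{hgh^{-1}}$ for $h\in G$.
A prime ideal $\fP$ divides $\fa_g$ if and only if $g$ lies in the inertia group of $\fP$, and $\fP^2$ divides $\fa_g$ if and only if $g$ lies in the wild inertia group (see \cite[Chapter IV]{Serre}).

For $\alpha\in\Oo_K$ we have $I(\theta)\alpha\in\IZ[\theta]$, and hence $\delta_g$ divides $I(\theta)(g\alpha-\alpha)$. Therefore
\begin{equation}\label{delta}
\delta_g\Oo_K=\fa_g\fb_g\qquad\text{with an integral ideal $\fb_g$ dividing $I(\theta)\Oo_K$}.
\end{equation}

The next lemma is essentially due to Gras \cite{GrasBesancon, GrasParis}. We include a proof because we allow the index to exceed $1$.

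\begin{lemma}\label{lem:Gras}
Let $K$ be an abelian field of degree $d$ with $\ind(K)\leq N$, and let $p>2^d(dN)^{d^2}$ be a prime. Then the ramification index of $p$ in $K$ is $1$, $2$, $3$, $4$ or $6$.
\end{lemma}
\begin{proof}
Choose $\theta$ with $I(\theta)\leq N$. Since $p\nmid d$ and $G$ is abelian, all primes above $p$ have the same inertia group, which is tame and cyclic. Let $\sigma$ be a generator, and let $e$ be its order.
Suppose that $e\notin\{1,2,3,4,6\}$. Then there is an integer $j$ coprime to $e$ with $1<j<e-1$.

Fix a prime $\fP$ above $p$. Then $\sigma$ acts on $\fP/\fP^2$ as multiplication by a primitive $e$-th root of unity $\zeta\in\Oo_K/\fP$.
As $p\nmid I(\theta)$, it follows from (\ref{delta}) that $\delta_\sigma$ has order $1$ at every prime above $p$. Hence $g\delta_\sigma\in\fP\setminus\fP^2$ for all $g\in G$.
Since $G$ is abelian, we have $g\delta_{\sigma^j}=\sum_{i=0}^{j-1}\sigma^i(g\delta_\sigma)$, and so
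\begin{equation*}
g\left(\delta_{\sigma^j}/\delta_\sigma\right)\equiv 1+\zeta+\dots+\zeta^{j-1}\pmod{\fP}\qquad (g\in G).
\end{equation*}
We multiply these $d$ congruences. As $\fa_{\sigma^j}=\fa_\sigma$, the norm of $\delta_{\sigma^j}/\delta_\sigma$ is $\pm n_2/n_1$, where $n_1$ and $n_2$ are the norms of $\fb_\sigma$ and $\fb_{\sigma^j}$. Both divide $I(\theta)^d$.
Thus $\zeta$ is a common root modulo $\fP$ of the cyclotomic polynomial $\Phi_e$ and of
\begin{equation*}
Q(X)=n_1(1+X+\dots+X^{j-1})^d\mp n_2,
\end{equation*}
and so $p$ divides their resultant $R$. We have $|Q(\xi)|\leq 2(dN)^d$ at each complex root $\xi$ of $\Phi_e$. Hence $|R|\leq 2^d(dN)^{d^2}<p$, and we conclude that $R=0$.

As $\Phi_e$ is irreducible, $Q$ vanishes at $\xi=\exp(2\pi i/e)$. So the $d$-th power of the cyclotomic unit $\eta=1+\xi+\dots+\xi^{j-1}$ is rational, and hence equal to $\pm1$. This is impossible, because $|\eta|=\sin(\pi j/e)/\sin(\pi/e)>1$.
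\end{proof}

In the following proposition the fields need not be abelian, and the index need not be bounded.

\begin{proposition}\label{Prop:Galois}
Let $m\geq 1$, let $F$ be a Galois extension of $\IQ$ of degree $k\geq 12m$, and let $S$ be a finite set of primes.
Then only finitely many Galois extensions $K$ of $\IQ$ with $F\subset K$ and $[K:F]=m$ have an integral generator whose index is an $S$-unit.
\end{proposition}
\begin{proof}
We can assume that $S$ contains the primes that ramify in $F$. Let $\Gamma$ be the group of $S$-units of $F$, which is finitely generated.
Let $K$ be a field as in the statement, let $\theta$ be such a generator, and put $G=\Gal(K/\IQ)$ and $H=\Gal(K/F)$.

The inertia group of any prime not above $S$ is contained in $H$. So (\ref{delta}) shows that $\delta_g$ is an $S$-unit for all $g\notin H$. Since $H$ is normal in $G$, it follows that
\begin{equation}\label{Sunit}
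a\theta-b\theta=b(\delta_{b^{-1}a})\text{ is an $S$-unit whenever } Ha\neq Hb.
\end{equation}
Now let $H$ act on $X=G$ by left multiplication, and put $z_a=a\theta$. Then $z\in Y$, and for $a\not\sim b$ we have
\begin{equation*}
P_{ab}(z)=\Nm_{K/F}(a\theta-b\theta)\in\Gamma.
\end{equation*}
Up to isomorphism there are only finitely many possibilities for the group $H$ and the $H$-set $X$.
By Proposition \ref{Prop:cross} all cross ratios of the conjugates of $\theta$ therefore lie in a finite set $\Lambda$ of non-zero algebraic numbers that depends only on $F$, $m$ and $S$.
Choose a finite set of primes $S'\supset S$ such that all elements of $\Lambda$ are $S'$-units.

Suppose that $p\notin S$ ramifies in $K$. Let $\fP$ be a prime above $p$, and let $\sigma\neq 1$ be in its inertia group, so that $\sigma\in H$. Choose $a,b\in G$ such that the cosets $H$, $Ha$, $Hb$ are distinct, and consider
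\begin{equation*}
\lambda=\frac{(\theta-\sigma\theta)(a\theta-b\theta)}{(\theta-a\theta)(\sigma\theta-b\theta)}\in\Lambda.
\end{equation*}
The factor $\theta-\sigma\theta$ lies in $\fP$, and the other three factors are $S$-units by (\ref{Sunit}). Hence $\ord_\fP(\lambda)>0$, and so $p\in S'$.
Thus $K$ is unramified outside $S'$, and the claim follows from Hermite's Theorem.
\end{proof}

We can now prove Theorem \ref{Thm:1}. Put $d=|G|$, $m=|G[12]|$ and $k=d/m$, so that (\ref{hyp}) means $k\geq 12m$.
Let $K$ be an abelian field with group $G$ and $\ind(K)\leq N$, and let $F$ be the fixed field of $G[12]$.
By Lemma \ref{lem:Gras} the inertia group of each prime $p>2^d(dN)^{d^2}$ lies in $G[12]$, and so these primes are unramified in $F$. By Hermite's Theorem there are only finitely many possibilities for $F$.
For each of them Proposition \ref{Prop:Galois}, applied with the set $S$ of primes up to $N$, leaves only finitely many possibilities for $K$. This proves Theorem \ref{Thm:1}.

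\section{Proof of Theorem \ref{Thm:2}}\label{sec:proof2}
For $m=2$ the assumption on $k$ in Proposition \ref{Prop:Galois} can be weakened as follows.

\begin{proposition}\label{Prop:quadratic}
Let $F$ be a Galois extension of $\IQ$ of degree at least $4$, and let $S$ be a finite set of primes.
Then only finitely many Galois extensions $K$ of $\IQ$ with $F\subset K$ and $[K:F]=2$ have an integral generator whose index is an $S$-unit.
\end{proposition}
\begin{proof}
We enlarge $S$ and define $\Gamma$, $\theta$, $G$ and $H$ as in the proof of Proposition \ref{Prop:Galois}, so that (\ref{Sunit}) holds. The group $H=\{1,\sigma\}$ is normal of order $2$, and hence central in $G$.
Choose $g_1=1,g_2,g_3,g_4$ in distinct cosets of $H$, and put
\begin{equation*}
x_i=g_i\theta,\qquad x_i'=\sigma x_i,\qquad \epsilon_i=x_i'-x_i=g_i\delta_\sigma.
\end{equation*}
The ideal $\fa_\sigma$ is invariant under $G$, so $\epsilon_1/\epsilon_i$ is an $S$-unit by (\ref{delta}). It is fixed by $\sigma$, and therefore it lies in $\Gamma$. For $1\leq i,j\leq 4$ we set
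\begin{equation*}
u_{ij}=\frac{\epsilon_1^2}{\epsilon_i\epsilon_j}(x_i-x_j)(x_i'-x_j'),\qquad
v_{ij}=-\frac{\epsilon_1^2}{\epsilon_i\epsilon_j}(x_i-x_j')(x_i'-x_j).
\end{equation*}
By (\ref{Sunit}) we have $u_{ij},v_{ij}\in\Gamma$ for $i\neq j$. Expanding the products gives
\begin{equation}\label{sum}
u_{ij}+v_{ij}=\epsilon_1^2\neq 0
\end{equation}
and
\begin{equation*}
s_{ij}:=\frac{u_{ij}-v_{ij}}{u_{ij}+v_{ij}}=\frac{2x_ix_i'+2x_jx_j'-(x_i+x_i')(x_j+x_j')}{\epsilon_i\epsilon_j}.
\end{equation*}
Thus $s_{ii}=-1$, and the $4\times 4$ matrix $(s_{ij})$ is a sum of three matrices of rank at most $1$. In particular, its determinant vanishes.

We claim that $\tau=v_{12}/u_{12}$ lies in a finite set that depends only on $F$ and $S$. For $i\neq j$ we get from (\ref{sum}) that
\begin{equation}\label{uniteq}
\frac{u_{ij}}{u_{12}}+\frac{v_{ij}}{u_{12}}-\tau=1.
\end{equation}
By the theorem of Evertse \cite{Evertse} and van der Poorten and Schlickewei \cite{PoortenSchlickewei}, the equation $y_1+y_2+y_3=1$ has only finitely many solutions in $\Gamma^3$ for which no subsum on the left vanishes.
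So we can assume that for all $i\neq j$ some subsum in (\ref{uniteq}) vanishes. By (\ref{sum}) this forces $\{u_{ij},v_{ij}\}=\{u_{12},v_{12}\}$, and hence $s_{ij}=\pm s_{12}$.
Then $s_{12}$ is a root of $\det(XA-\mathrm{Id})$, where $A$ is one of the finitely many $4\times4$ matrices with zeros on the diagonal and entries $\pm1$ elsewhere. These polynomials have constant term $1$, so there are only finitely many possibilities for $s_{12}$.
Since $\tau=(1-s_{12})/(1+s_{12})$, the claim follows.

By (\ref{sum}) we have $\epsilon_1^2=u_{12}(1+\tau)$. Hence $\epsilon_1$ is an $S'$-unit for a finite set $S'\supset S$ that depends only on $F$ and $S$.
If $p\notin S$ ramifies in $K$, then $\sigma$ lies in the inertia group of each prime $\fP$ above $p$. So $\fP$ divides $\epsilon_1=\delta_\sigma$, and $p\in S'$. We conclude by Hermite's Theorem.
\end{proof}

To deduce Theorem \ref{Thm:2}, let $K$ be an abelian field of degree $d$ with group $G$ and $\ind(K)\leq N$.
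As in Section \ref{sec:proof1}, Lemma \ref{lem:Gras} shows that the fixed field $F$ of $G[12]$ belongs to a finite set.
If $d$ is odd then $G[12]$ is trivial and $K=F$; this is the case treated by Gras.
If $d$ is even then $|G[12]|=2$, and $[F:\IQ]=d/2\geq 5$ because $d/2$ exceeds $1$ and is coprime to $6$. Hence Proposition \ref{Prop:quadratic} applies, with $S$ the set of primes up to $N$, and Theorem \ref{Thm:2} follows.

\end{document}
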